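\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Multiplicity one by convexity]{A convexity proof of the multiplicity one property for the Allen-Cahn equation in $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that a solution of the Allen-Cahn equation in $\R^2$ with linear energy growth has a unique blowing down limit, that this limit has multiplicity one, and that the solution converges exponentially to the one dimensional profile along each end. The last two facts were proved by K.~Wang for solutions of finite Morse index. Our proof rests on Modica's inequality and elementary convexity, and needs no assumption on the Morse index.
\end{abstract}

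\maketitle

\section{Introduction}

Consider a solution $u\in C^2(\R^2)$ of
\begin{equation}\label{AC}
\Delta u=W'(u),\qquad |u|\leq 1.
\end{equation}
Here $W\in C^{2,\alpha}([-1,1])$ is a double-well potential: $W>0$ in $(-1,1)$, $W(\pm1)=W'(\pm1)=0$ and $W''(\pm1)>0$. We do not require $W$ to be even. Throughout the paper $u$ is nonconstant and satisfies
\begin{equation}\label{growth}
\int_{B_R(0)}\frac12|\nabla u|^2+W(u)\leq CR,\quad\forall R>0.
\end{equation}
(If $W$ is given on $\R$ and is uniformly convex outside $(-1,1)$, the bound $|u|\leq1$ is automatic. Indeed, $(|u|-1)_+^2\leq CW(u)$ is then subharmonic, and by \eqref{growth} its averages over large balls tend to $0$.)

Let $g$ be the one dimensional profile, defined by $g'=\sqrt{2W(g)}$ and $g(0)=0$. It solves $g''=W'(g)$ and increases from $-1$ to $1$. Put
\[\sigma_0:=\int_\R g'(t)^2dt,\qquad u_\varepsilon(X):=u(\varepsilon^{-1}X).\]
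The first result describes the blowing down limit.

\begin{thm}\label{thm1}
There are distinct rays $L_i=\{te_i:t\geq0\}$, with $|e_i|=1$, and numbers $n_i\geq1$, $1\leq i\leq N$, such that the following hold as $\varepsilon\to0$, without passing to a subsequence.
\begin{itemize}
\item[(i)] $u_\varepsilon\to\pm1$ locally uniformly outside $\Sigma:=\bigcup_iL_i$.
\item[(ii)] Weakly as Radon measures,
\begin{align*}
\frac2\varepsilon W(u_\varepsilon)\,dX&\rightharpoonup\sigma_0\sum_in_i\,\mathcal H^1\lfloor_{L_i},\\
\varepsilon\nabla u_\varepsilon\otimes\nabla u_\varepsilon\,dX&\rightharpoonup\sigma_0\sum_in_i\,e_i^\bot\otimes e_i^\bot\,\mathcal H^1\lfloor_{L_i}.
\end{align*}
\item[(iii)] $\sum_in_ie_i=0$.
\end{itemize}
In particular, $u$ determines $\Sigma$ and the multiplicities $n_i$.
\end{thm}

The main result is the multiplicity one property.

\begin{thm}\label{thm2}
$n_i=1$ for all $i$.
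\end{thm}

The last result gives the behavior of $u$ along each ray.

\begin{thm}\label{thm3}
Take coordinates in which $e_i=(1,0)$. Let $\lambda_\pm>0$ be such that the closed cone $\{-\lambda_-x\leq y\leq\lambda_+x\}$ meets $\Sigma$ only in $L_i$. Then, possibly after reversing the $y$ axis, there are constants $t_i$, $C$ and $R_0$ such that
\[\sup_{-\lambda_-x\leq y\leq\lambda_+x}\big|u(x,y)-g(y-t_i)\big|\leq Ce^{-\frac xC},\quad\forall x>R_0.\]
\end{thm}

Subsequential blowing down limits, with integer multiplicities, are provided by the theory of Hutchinson and Tonegawa \cite{HT}. Their uniqueness is due to Wang \cite{Wang}. In the same paper Theorems \ref{thm2} and \ref{thm3} are proved under the additional hypothesis that $u$ has finite Morse index, the cone being the one bounded by the bisectors between $L_i$ and its neighbors. See also Gui \cite[Theorem 1.3]{Gui2} for an earlier structure theorem under this hypothesis, and del Pino, Kowalczyk and Pacard \cite{DKP} for the refined asymptotics of multiple-end solutions. The proof in \cite{Wang} uses the classification of stable solutions and Tonegawa's estimates \cite{Ton} to write the nodal set as a union of graphs. It then fits a chain of translates of $g$ to $u$ and estimates their interaction, extending a method of Gui \cite{Gui}.

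None of these steps is needed here, nor is \cite{HT}. We work with the convex function $U$ introduced by Smyrnelis \cite{Smy}. The idea of applying $U$ to the blowing down problem, Lemma \ref{lem Lip}, and the identification of $n_i$ with a jump of $\nabla U$ at infinity are all taken from \cite[Section 2]{Wang}. We add two observations. First, at infinity $\nabla U$ approaches a face of a convex set, and this alone forces limits of translates of $u$ to be one dimensional. Second, after subtracting a linear function, $U$ is monotone in the direction of an end and lies above a wedge of the full opening. Hence no transition layer can drift away from the ray, and Theorem \ref{thm2} follows in a few lines.

Theorem \ref{thm3} is then obtained from a differential inequality based on the Hamiltonian identity and the spectral gap of $g$. This scheme is well known, see \cite{Sch,Gui,Fus,Wang}. We apply it to $u_x$, which avoids any modulation parameter. Apart from standard linear theory, the only result we quote is Modica's inequality.

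We mention a consequence, which is not used below. For $W(u)=(1-u^2)^2/4$, Theorem \ref{thm3} shows that $u$ is a multiple-end solution, and such solutions have finite Morse index \cite{KLP}. Conversely, Wang and Wei \cite{WW} proved that finite Morse index implies \eqref{growth}. Thus the two conditions are equivalent.

We write $X=(x,y)$, and $e^\bot$ is the counterclockwise rotation of $e$ by $\pi/2$. Cones have their vertex at the origin. The positive constants $C$ and $c$ may depend on $u$ and on the cones involved, and may change from line to line.

Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Sections 2, 3 and 4 respectively.

\section{Uniqueness of the blowing down limit}

By interior estimates, $u$ is bounded in $C^{3,\alpha}(\R^2)$. Modica's inequality \cite{Mod} states that every entire solution of \eqref{AC} satisfies
\begin{equation}\label{Modica}
|\nabla u|^2\leq2W(u).
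\end{equation}
By \eqref{AC}, both rows of the symmetric matrix below are curl free. So, as in \cite{Smy}, there is a function $U$ with
\begin{equation}\label{Hess}
\nabla^2U=\begin{bmatrix}u_x^2-u_y^2+2W(u)&2u_xu_y\\2u_xu_y&u_y^2-u_x^2+2W(u)\end{bmatrix}
=2\nabla u\otimes\nabla u+\big(2W(u)-|\nabla u|^2\big)I.
\end{equation}
This formula holds in any orthonormal coordinates. By \eqref{Modica}, $U$ is convex, and $\Delta U=4W(u)$. We are free to add an affine function to $U$.

\begin{lem}\label{lem Lip}
$\nabla U$ is bounded.
\end{lem}
\begin{proof}
We may assume $U(0)=0$ and $\nabla U(0)=0$, so that $U\geq0$. The mean of $U$ over $\partial B_r(0)$ has derivative $\frac1{2\pi r}\int_{B_r(0)}4W(u)\leq C$, so it is at most $Cr$. The mean value inequality on $B_{|X|}(X)\subset B_{2|X|}(0)$ gives $U(X)\leq C|X|$. A convex function with linear growth has bounded gradient.
\end{proof}

Let $K$ be the closed convex hull of $\nabla U(\R^2)$. It is compact. For a unit vector $e$, the face
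\[F(e):=\{p\in K:\ p\cdot e\geq q\cdot e\ \text{ for all }q\in K\}\]
is a point or a segment orthogonal to $e$.

\begin{lem}\label{lem limit}
Suppose $|X_k|\to\infty$ and $X_k/|X_k|\to e$, and take coordinates in which $e=(1,0)$. Along a subsequence,
\[u(X_k+\cdot)\to w\ \text{ in }C^2_{loc}(\R^2),\qquad\nabla U(X_k+\cdot)\to\Phi=(\Phi_1,\Phi_2)\ \text{ in }C^1_{loc}(\R^2).\]
Moreover,
\begin{itemize}
\item[(i)] $\Phi$ takes its values in $F(e)$;
\item[(ii)] either $w\equiv\pm1$, or $w=g(\pm(y-t))$ for some $t\in\R$;
\item[(iii)] $\partial_y\Phi_2=2w_y^2$.
\end{itemize}
\end{lem}
\begin{proof}
The convergence follows from the bounds on $u$ and $\nabla U$ and from \eqref{Hess}. By convexity, for any $X$ and $Y$,
\[\big(\nabla U(X_k+X)-\nabla U(Y)\big)\cdot(X_k+X-Y)\geq0.\]
Dividing by $|X_k|$ and letting $k\to\infty$ gives $\Phi(X)\cdot e\geq\nabla U(Y)\cdot e$. This is (i).

In particular $\Phi_1$ is constant, so by \eqref{Hess}
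\[0=\partial_x\Phi_1=2w_x^2+\big(2W(w)-|\nabla w|^2\big).\]
Both terms are nonnegative. Hence $w$ depends only on $y$, and $w_y^2=2W(w)$. Now (iii) follows from \eqref{Hess}. Also, at $y=0$, $w$ has the same Cauchy data as one of the functions listed in (ii), and (ii) follows from uniqueness for $w_{yy}=W'(w)$.
\end{proof}

Call $e$ an \emph{end direction} if some limit $w$ in Lemma \ref{lem limit} is nonconstant. In this case $\Phi_2$ increases by $2\sigma_0$ along a vertical line, so $F(e)$ has length at least $2\sigma_0$. Since $K$ has finite perimeter, there are only finitely many end directions $e_1,\dots,e_N$. We define
\begin{equation}\label{def n}
L_i:=\{te_i:t\geq0\},\qquad\Sigma:=\bigcup_iL_i,\qquad n_i:=\frac{\text{length of }F(e_i)}{2\sigma_0}\geq1.
\end{equation}

Next we recall the usual decay estimate.

\begin{lem}\label{lem decay}
There is a $\delta\in(0,1)$ such that, if $|u|\geq1-\delta$ in $B_r(X)$, then
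\[1-|u(X)|+|\nabla u(X)|+|\nabla^2U(X)|\leq Ce^{-cr}.\]
\end{lem}
\begin{proof}
Translate $X$ to the origin. If $\delta$ is small, $v:=1-|u|$ satisfies $\Delta v\geq\kappa^2v$ in $B_r(0)$, for some $\kappa>0$ depending only on $W$. By the maximum principle,
\[v\leq\frac{\cosh\kappa x+\cosh\kappa y}{\cosh(\kappa r/2)}\quad\text{in }[-r/2,r/2]^2.\]
Hence $v(0)\leq4e^{-\kappa r/2}$. Finally, $|\nabla u|^2+|\nabla^2U|\leq CW(u)\leq Cv^2$.
\end{proof}

Let $S$ be a component of $\R^2\setminus\Sigma$. By the definition of $\Sigma$, $|u|\to1$ at infinity in each closed cone contained in $S\cup\{0\}$. Using this in a slightly larger cone, we see from Lemma \ref{lem decay} that $\nabla^2U$ decays exponentially there. Integrating along rays and circular arcs, we find a vector $p_S\in K$ such that
\begin{equation}\label{sector}
1-|u|+|\nabla u|+|\nabla U-p_S|\leq Ce^{-c|X|}\quad\text{in each closed cone contained in }S\cup\{0\}.
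\end{equation}
Note that $N\geq1$. Otherwise \eqref{sector} holds in $\R^2$, so $\int4W(u)=\int\Delta U=0$ and $u$ is constant.

\begin{lem}\label{lem edge}
Take coordinates in which $e_i=(1,0)$. Let $p^+$ and $p^-$ be the vectors $p_S$ of the components just above and just below $L_i$. Then $F(e_i)$ is the segment $[p^-,p^+]$, and $p^+-p^-=2\sigma_0n_ie_i^\bot$.
\end{lem}
\begin{proof}
For small $s>0$, Lemma \ref{lem limit}(i) applied along the rays through $(1,\pm s)$ gives
\[(p^\pm-q)\cdot(1,\pm s)\geq0,\quad\forall q\in K.\]
Letting $s\to0$ shows that $p^\pm\in F(e_i)$. For $q\in F(e_i)$ the same inequalities then read $p^-_2\leq q_2\leq p^+_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Part (i) follows from \eqref{sector}. Part (iii) holds because the jumps $p^+-p^-$ add up to zero around the origin.

Let $U_\varepsilon(X):=\varepsilon U(\varepsilon^{-1}X)$. The maps $\nabla U_\varepsilon$ are uniformly bounded and converge to $p_S$ in each component $S$. By Lemma \ref{lem edge},
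\[\nabla^2U_\varepsilon\,dX\rightharpoonup\nu:=2\sigma_0\sum_in_i\,e_i^\bot\otimes e_i^\bot\,\mathcal H^1\lfloor_{L_i}\]
as distributions, and hence as measures, since $\nabla^2U_\varepsilon\geq0$. Taking the trace gives the first limit in (ii). By \eqref{Hess},
\[\nabla^2U_\varepsilon=2\varepsilon\nabla u_\varepsilon\otimes\nabla u_\varepsilon+\xi_\varepsilon I,\qquad\xi_\varepsilon:=\frac2\varepsilon W(u_\varepsilon)-\varepsilon|\nabla u_\varepsilon|^2\geq0.\]
Any weak limit $\xi$ of $\xi_\varepsilon dX$ thus satisfies $0\leq\xi I\leq\nu$. The density of $\nu$ has rank one, so $\xi=0$. This gives the second limit in (ii).
\end{proof}

\section{The multiplicity one property}

Fix $i$, take coordinates in which $e_i=(1,0)$, and put $a:=\sigma_0n_i>0$. By Lemma \ref{lem edge}, after subtracting a linear function from $U$ we have
\begin{equation}\label{normal}
p^\pm=(0,\pm a),\qquad F(e_i)=\{0\}\times[-a,a].
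\end{equation}
We keep this normalization for the rest of the paper.

\begin{proof}[Proof of Theorem \ref{thm2}]
We have two inequalities valid in the whole plane:
\begin{equation}\label{key}
U_x\leq0,\qquad U(x,y)\geq a|y|-C.
\end{equation}
The first one follows from \eqref{normal} and the definition of $F(e_i)$. For the second, let $X\to\infty$ along the ray through $(1,\pm s)$, with $s>0$ small and fixed. By \eqref{sector}, $\nabla U(X)\to p^\pm$ exponentially, so $U(X)-X\cdot\nabla U(X)$ has a finite limit $b^\pm$. The tangent planes of $U$ at $X$ therefore converge to $\pm ay+b^\pm$, and they lie below $U$ by convexity.

By \eqref{key}, the monotone limit
\[V(y):=\lim_{x\to+\infty}U(x,y)\]
exists, and $V(y)\geq a|y|-C$. Take any $x_k\to+\infty$, and let $w$ and $\Phi$ be given by Lemma \ref{lem limit} for $X_k=(x_k,0)$. Then $V'=\Phi_2(0,\cdot)$, and so
\begin{equation}\label{V}
|V'|\leq a,\qquad V''=2w_y^2.
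\end{equation}
Thus $V'$ is nondecreasing, and the lower bound on $V$ forces
\begin{equation}\label{slopes}
V'(\pm\infty)=\pm a.
\end{equation}
Integrating \eqref{V} gives $a=\int_\R w_y^2dy$. By Lemma \ref{lem limit}(ii), this integral is $0$ or $\sigma_0$. Since $a>0$, $w$ is nonconstant and $a=\sigma_0$. That is, $n_i=1$.
\end{proof}

\section{Exponential convergence along the ends}

Call a cone $\{-\lambda_-x\leq y\leq\lambda_+x\}$, with $\lambda_\pm>0$, \emph{admissible} if it meets $\Sigma$ only in $L_i$. An admissible cone remains admissible when it is slightly widened on both sides.

\begin{lem}\label{lem unif}
There is a function $G(y)=g(\pm(y-t_i))$ such that $u(x,\cdot)\to G$ in $C^1_{loc}(\R)$ as $x\to+\infty$. Moreover, if $J_x$ denotes the slice of an admissible cone at $x$, then
\begin{equation}\label{unif}
\|u(x,\cdot)-G\|_{L^\infty(J_x)}+\|u_y(x,\cdot)-G'\|_{L^2(J_x)}+\|u_x(x,\cdot)\|_{L^2(J_x)}\to0.
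\end{equation}
\end{lem}
\begin{proof}
We claim that $|u|\to1$ as $|y|\to\infty$ in any admissible cone. Otherwise the cone contains points $X_k=(x_k,y_k)$ with, say, $y_k\to+\infty$, for which the limit $w$ in Lemma \ref{lem limit} is nonconstant. Their limiting direction is then an end direction, so it is $e_i$. Since $U_y$ is nondecreasing in $y$, for any $y$ and $M$ we have
\[a\geq\Phi_2(0,y)=\lim_{k\to\infty}U_y(x_k,y_k+y)\geq\lim_{k\to\infty}U_y(x_k,M)=V'(M).\]
By \eqref{slopes}, $\Phi_2(0,\cdot)\equiv a$. This contradicts Lemma \ref{lem limit}(iii) and proves the claim.

Applying the claim in a wider cone and using Lemma \ref{lem decay}, we obtain
\begin{equation}\label{tail}
1-|u|+|\nabla u|\leq Ce^{-c|y|}\quad\text{in any admissible cone}.
\end{equation}
In particular, for $M$ large, $u$ has a fixed sign in each of the two parts $\{y>M\}$ and $\{y<-M\}$ of the cone. By Section 3, every subsequential limit of $u(x+\cdot,\cdot)$ as $x\to+\infty$ has the form $w=g(\pm(y-t))$. The sign is determined by the preceding remark, and then $t$ is determined by $V''=2w_y^2$. Hence the limit is unique, and we call it $G$. This local convergence and \eqref{tail} give \eqref{unif}.
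\end{proof}

The function $G'$ has no zeros and lies in the $L^2$ kernel of $-\frac{d^2}{dy^2}+W''(G)$, whose essential spectrum starts at $\min W''(\pm1)>0$. So $0$ is the lowest eigenvalue, and it is simple and isolated. Hence there is a $\mu>0$ such that
\begin{equation}\label{gap}
\int_\R\psi'^2+W''(G)\psi^2\geq\mu\int_\R\psi^2-\frac\mu{\sigma_0}\Big(\int_\R\psi G'\Big)^2,\quad\forall\psi\in H^1(\R).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm3}]
Choose $\chi\in C_0^\infty(\R)$ with $\chi=1$ on $[-\lambda_-,\lambda_+]$, such that $\eta(x,y):=\chi(y/x)$, defined for $x\geq1$, is supported in an admissible cone. Let
\[\phi:=\eta u_x,\qquad m(x):=\int_\R\phi(x,y)^2dy.\]
By \eqref{unif}, $m(x)\to0$ as $x\to+\infty$. The derivatives of $\eta$ are bounded. On their support, whose slices have length $O(x)$, \eqref{sector} and \eqref{normal} give $|u_x|+|U_x|\leq Ce^{-cx}$.

Since $\Delta\phi=W''(u)\phi+2\nabla\eta\cdot\nabla u_x+u_x\Delta\eta$, an integration by parts in $y$ yields
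\begin{equation}\label{m}
\frac12m''=\int_\R\big(\phi_x^2+\phi_y^2+W''(u)\phi^2\big)dy+O(e^{-cx}).
\end{equation}
By \eqref{Hess}, we also have the Hamiltonian identity
\[\int_\R\phi u_y\,dy=\frac12\int_\R\eta U_{xy}\,dy=-\frac12\int_\R\eta_yU_x\,dy=O(e^{-cx}).\]
Together with \eqref{unif}, this shows that
\[\Big(\int_\R\phi G'dy\Big)^2\leq o(1)m+Ce^{-cx},\qquad\int_\R\big|W''(u)-W''(G)\big|\phi^2dy\leq o(1)m.\]
Combining these bounds with \eqref{gap} and \eqref{m}, we find an $R_0\geq1$ such that
\[m''\geq\mu m-Ce^{-cx},\quad\forall x\geq R_0.\]
Take $0<\gamma<\min\{c,\sqrt\mu\}$. For $A$ large, $z:=m-Ae^{-\gamma x}$ satisfies $z''\geq\mu z$, $z(R_0)\leq0$ and $z(+\infty)=0$. By the maximum principle, $m\leq Ae^{-\gamma x}$.

Because $\phi_y$ is bounded, $\sup_y|\phi(x,y)|^3\leq Cm(x)$. Hence $|u_x|\leq Ce^{-cx}$ when $x\geq R_0$ and $-\lambda_-x\leq y\leq\lambda_+x$. The horizontal half-line to the right of such a point stays in this region, and therefore
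\[|u(x,y)-G(y)|\leq\int_x^{+\infty}|u_x(s,y)|\,ds\leq Ce^{-cx}.\qedhere\]
\end{proof}

\end{document}
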